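\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathpazo,microtype,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\O}{\mc{O}}
\renewcommand{\P}{\mathbb{P}}

\title[Resolution in bounded codimension]{On resolution of singularities in bounded codimension and over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A. Perry and S. Schreieder have announced resolution of singularities over perfect fields whose characteristic is large with respect to the dimension. We show that, over an infinite perfect field of characteristic greater than $(5c)^{2c^{3}}$, a variety of arbitrary dimension can be resolved away from a closed subset of codimension greater than $c$. It follows that varieties of dimension at most $c$ over any finitely generated extension of such a field have a resolution, whatever the transcendence degree.
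\end{abstract}

\maketitle

Let $X$ be a variety over a field of characteristic $p>0$, that is, an integral separated scheme of finite type. The problem of resolution of singularities asks for a regular variety $X'$ with a proper birational morphism $X'\to X$. A resolution exists if

\begin{itemize}
\item $\dim X\le 3$, see \cite{abh66} and \cite{cp19}, or
\item the field is perfect and $p$ is large with respect to the number of variables and the degrees of the equations of $X$, see \cite{adj97} and \cite{bgmw11}, or
\item the field is perfect and $p$ is large with respect to $\dim X$ alone, as announced by Perry and Schreieder with a sketch of proof \cite{ps26}.
\end{itemize}

A variety of dimension $d$ over a finitely generated extension $K$ of a perfect field $k$ is the generic fibre of a $k$-variety of dimension $d+\operatorname{trdeg}(K/k)$. The last result therefore applies to it, but with a bound on $p$ that depends on $K$: it gives no prime $p$ for which all such fourfolds can be resolved. However, the generic fibre only contains points of codimension at most $d$. Our main result is that the bound depends only on this codimension.

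\begin{theorem}\label{main}
Let $c\ge 2$ and let $k$ be an infinite perfect field of characteristic $p>(5c)^{2c^{3}}$. Let $Z$ be a variety over $k$ of any dimension and $D\subsetneq Z$ a closed subset. There exist an open subset $Z^{\circ}\subset Z$, whose complement has codimension greater than $c$, and a projective birational morphism $Z'\to Z^{\circ}$ such that $Z'$ is smooth and the inverse image of $D$ is a strict normal crossings divisor.
\end{theorem}

The theorem and its two corollaries are new for $c\ge 4$.

\begin{corollary}\label{fields}
Let $c$ and $k$ be as above, and let $K$ be any finitely generated extension of $k$. Every variety $X$ over $K$ of dimension at most $c$, geometrically reduced or not, admits a projective birational morphism $X'\to X$ with $X'$ regular.
\end{corollary}

\begin{corollary}\label{essential}
Let $c$ and $k$ be as above. Let $X$ be an integral separated scheme of dimension at most $c$, of finite type over a localization of a finitely generated $k$-algebra, and let $D\subsetneq X$ be closed. There is a projective birational morphism $X'\to X$ such that $X'$ is regular and the inverse image of $D$ is a strict normal crossings divisor.
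\end{corollary}

These resolutions are weak: they may modify the regular locus. We do not treat fields such as $k((t))$, and over a finite field we only get a resolution after a finite extension of the constants.

The outline of the proof is classical. We reduce multiplicities by Albanese's method of projecting from singular points, as Abhyankar did for threefolds \cite{abh66}, \cite{cut09}. We then fibre the variety in curves and use induction on the dimension, as in \cite{adj97} and \cite{bp96}; the argument of \cite{ps26} also builds on \cite{bp96}. The difficulty is to keep the dimension out of the estimates. To do so, we run Albanese's method over the local ring of a non-closed point. This needs two new inequalities. Lemma~\ref{albanese} estimates the effect of projecting from a point with arbitrary, possibly inseparable, residue field, and Lemma~\ref{lech} shows that the process stops.

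\section{Bounded points and generic projections}

Throughout, $k$ is an infinite perfect field of characteristic $p$. Let $g:\Gamma\to S$ be a morphism of varieties of the same dimension, with $S$ smooth. If $g$ is quasi-finite at $y\in\Gamma$, the \emph{local degree} $\deg_{y}(g;\Gamma)$ is the rank of $\O_{\Gamma,y}^{\sh}$ over $\O_{S,g(y)}^{\sh}$; otherwise it is $\infty$. We extend it additively to effective cycles, and do the same for the multiplicity $\mult_{y}$.

Recall that the local degree is upper semicontinuous in $y$ and is at least $\mult_{y}\Gamma$. At a closed point, it is the Hilbert--Samuel multiplicity of the ideal generated by $\mf{m}_{g(y)}$. If it is less than $p$, then $g$ is generically \'etale on every component through $y$.

Let $Y$ be a normal variety of dimension $N\ge 2$ with a reduced divisor $D$. For $f=(f_{1},\dots,f_{N})\in\O_{Y,y}^{N}$ write $f^{-}=(f_{1},\dots,f_{N-1})$ and $df=df_{1}\wedge\dots\wedge df_{N}$, and let $R(f)$ be the effective Weil divisor of $df$. Put
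\[\mu_{y}(f)=\deg_{y}(f;Y),\qquad \nu_{y}(f)=\deg_{y}(f^{-};R(f)+D),\]
with $\nu_{y}(f)=\infty$ if $df=0$. We say that $y$ is \emph{$b$-bounded} if $\mu_{y}(f),\nu_{y}(f)\le b$ for some $f$. The $b$-bounded points form an open subset. Points of codimension at most $1$ are $1$-bounded.

\begin{lemma}\label{jets}
Assume that $k$ is algebraically closed and $y$ is closed. Let $f\in\mf{m}_{y}^{\oplus N}$ satisfy $\mu_{y}(f),\nu_{y}(f)\le b$, and put $r=Nb^{2}+2$. If $g\equiv f$ modulo $\mf{m}_{y}^{r}$, then $\mu_{y}(g),\nu_{y}(g)\le b$.
\begin{proof}
We work in the henselization, with maximal ideal $\mf{m}$. If a parameter ideal has multiplicity $e$, its integral closure contains $\mf{m}^{e}$, as one checks on its Rees valuations. Changing its generators by elements of $\mf{m}^{e+1}$ thus changes neither the integral closure nor the multiplicity. Hence $\mu_{y}(g)=\mu_{y}(f)$ and $\deg_{y}(g^{-};R(f)+D)=\nu_{y}(f)$.

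If $y\notin R(f)$, then $y\notin R(g)$ and we are done. Otherwise, let $\delta$ be the pullback of an equation of the germ $f_{*}R(f)$. The ideal $(f^{-},\delta^{N})$ has multiplicity at most $Nb^{2}$. The derivations $\delta\,\partial/\partial f_{i}$ are regular, so $\epsilon=\delta^{N}dg/df$ is regular and congruent to $\delta^{N}$ modulo $\mf{m}^{r-1}$. It follows that $(g^{-},\epsilon)$ and $(g^{-},\delta^{N})$ have the same finite multiplicity. We conclude because $R(g)=R(f)+\dv\epsilon-\dv\delta^{N}$.
\end{proof}
\end{lemma}

\begin{proposition}\label{projection}
Assume that $Y$ is projective, that $c\ge 1$ and that $p>2c+1$. Put $b'=(2c+1)^{c+2}b$. There exist a finite separable morphism $\pi:Y\to\P^{N}$, with ramification divisor $R$, and a rational point $o\notin\pi(R+D)$ with the following property. If $\rho$ is the projection from $o$, then
\[\deg_{y}(\pi;Y)\le b',\qquad\deg_{y}(\rho\pi;R+D)\le b'\]
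at every $b$-bounded point $y$ of codimension at most $c$.
\begin{proof}
Let $H$ be the space of sections of a very ample line bundle which surjects onto the jets modulo $\mf{m}^{Nb'^{2}+2}$ at every geometric point. We show that $\pi=(\sigma_{0}:\dots:\sigma_{N})$ and $o=(0:\dots:0:1)$ work for general $\sigma\in H^{N+1}$. For this we may extend scalars to $\bar{k}$. By Bertini's theorem, $\pi$ is finite and \'etale over $o$, and $o\notin\pi(D)$.

Fix a closed $b$-bounded point $y$ and a section $\sigma_{0}$ with $\sigma_{0}(y)\neq 0$. Dividing by $\sigma_{0}$, regard the space $H_{y}$ of sections vanishing at $y$ as a space of functions. Let $\mathrm{Fl}$ be the variety of flags $W^{-}\subset W\subset H_{y}$ of dimensions $N-1$ and $N$. Call a flag \emph{good} if an adapted basis $f$ satisfies $\mu_{y}(f),\nu_{y}(f)\le b'$.

Goodness is an open condition. Indeed, let $f_{t}$ be a family over a smooth base $T$. The divisor of the relative form $df_{t}$ on $Y\times T$ restricts to $R(f_{t})$ whenever $df_{t}\neq0$, because $Y$ is smooth in codimension $1$. So $\mu_{y}(f_{t})$ and $\nu_{y}(f_{t})$ are local degrees at $(y,t)$ of maps to $\A^{N}\times T$ and $\A^{N-1}\times T$.

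It is enough to prove that the bad flags have codimension greater than $c$. For then the pairs $(y,\sigma)$ with $y$ a $b$-bounded point violating the conclusion have codimension greater than $c$, and so do the points $y$ violating it for general $\sigma$.

Put $n=\min(c+1,N)$. A Schubert variety in $\mathrm{Fl}$ of dimension at most $c$ only involves simple reflections $s_{i}$ with $N-c\le i\le N+c-1$. Hence, for any subspaces $W_{0}\subset W_{1}\subset H_{y}$ of dimensions $N-n$ and $N+c$, one of its translates lies in
\[\Sigma=\{W_{0}\subset W^{-}\subset W\subset W_{1}\}.\]
A subvariety of codimension $j\le c$ has positive intersection number with some Schubert variety of dimension $j$, so it meets $\Sigma$. We are reduced to finding $W_{0},W_{1}$ for which every flag in $\Sigma$ is good.

Choose $x\in\mf{m}_{y}^{\oplus N}$ with $\mu_{y}(x),\nu_{y}(x)\le b$. The henselian germ $\Delta=x_{*}(R(x)+D)$ has multiplicity at most $b$. After a general linear change of $x$, the restriction of its equation to $x_{n+1}=\dots=x_{N}=0$ has an initial form $Q$ of degree at most $b$.

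For $1\le i\le n+c$, choose a general form $P_{i}$ of degree $i$ in $x_{1},\dots,x_{n}$. Any $n-1$ of these forms meet transversally in $\P^{n-1}$, at points where neither $Q$ nor the other forms vanish. Since $n+c<p$, Euler's formula shows that the Jacobian of these $n-1$ forms and any other $P_{i}$ does not vanish there either.

Let $W_{0}$ be spanned by $x_{n+1},\dots,x_{N}$, and $W_{1}$ by $W_{0}$ and the $P_{i}$. A flag between them has an adapted basis
\[f=(x_{n+1},\dots,x_{N},\phi_{1},\dots,\phi_{n}),\]
where the $\phi_{j}$ are polynomials in $x_{1},\dots,x_{n}$ whose initial forms are distinct $P_{i}$. Let $J$ be their Jacobian. Then $x_{*}(R(f)+D)=\Delta+\mu_{y}(x)\dv J$, and the initial forms involved are regular sequences. Therefore
\[\mu_{y}(f)\le b(2c+1)^{n}\le b',\qquad\nu_{y}(f)\le(2c+1)^{n-1}(b+2cnb)\le b'.\]
By Lemma~\ref{jets}, these bounds persist when we replace the generators of $W_{0}$ and $W_{1}$ by elements of $H_{y}$ with the same jets.
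\end{proof}
\end{proposition}

\section{Projecting from a non-rational point}

Albanese's method rests on a simple fact: requiring a linear system to pass through a rational point costs one section, and lowers the degree by at least the multiplicity of the point. For a non-rational point, the new base locus may have positive dimension. We show that the ratio between the two losses is still controlled.

Put $\gamma_{m}=3^{m}(m+1)!$. The next lemma is a linear version of Freiman's lemma; for its combinatorial part compare \cite{mr10}.

\begin{lemma}\label{freiman}
Let $F/\kappa$ be a finitely generated field extension of transcendence degree $j\ge 1$. Let $U\subset F$ be a finite dimensional subspace containing $1$ and a transcendence basis. For $a\ge1$, the span $U^{a}$ of the products of $a$ elements of $U$ satisfies
\[\dim U^{a}\ge\gamma_{j}^{-1}(a+1)^{j}\dim U.\]
\begin{proof}
First, let $A\subset\mathbb{R}^{j}$ be a finite set which spans $\mathbb{R}^{j}$ affinely. We claim that, for $t\ge1$, the $t$-fold sumset $tA$ has at least $(|A|-j)t^{j}/j!$ elements, and hence at least $|A|t^{j}/(j+1)!$.

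This is clear if $|A|=j+1$. Otherwise, remove a vertex $v$ of the convex hull such that the remaining set $A'$ still spans. Choose $j$ affinely independent points of $A'$ on a facet of its convex hull visible from $v$. There are $\binom{t+j-1}{j}\ge t^{j}/j!$ sums of $t$ terms among these points and $v$ in which $v$ occurs. They are distinct and lie outside $tA'$, so the claim follows by induction.

The lemma is trivial for $a=1$, so let $a\ge2$. Extend to $F$ the lexicographic monomial valuation in a transcendence basis contained in $U$. The set $S\subset\mathbb{Q}^{j}$ of values of $U$ spans affinely. For $\lambda\ge1$, let $S_{\lambda}\subset S$ be the set of values at which the graded piece of $U$ has dimension at least $\lambda$.

If $S_{\lambda}$ is not empty, pick $v\in S_{\lambda}$ and a spanning set $A_{\lambda}$ with $S_{\lambda}\subset A_{\lambda}\subset S$. The graded pieces of $U^{a}$ have dimension at least $\lambda$ on $v+(a-1)A_{\lambda}$. Summing over $\lambda$ gives $\dim U^{a}\ge(a-1)^{j}\dim U/(j+1)!$, and $a-1\ge(a+1)/3$.
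\end{proof}
\end{lemma}

\begin{lemma}\label{albanese}
Let $\Gamma$ be a projective variety of dimension $m\ge1$ over an infinite field $\kappa$. Let $V\subset H^{0}(\Gamma,L)$ be a base point free linear system defining a finite morphism. Let $y$ be a closed point, $V'\subset V$ the subspace of sections vanishing at $y$, and $r$ its codimension. Denote by $L'$ the moving part of $V'$ on a blow-up of $\Gamma$, with $L'=0$ if $V'=0$. Then
\[L^{m}-L'^{m}\ge\gamma_{m}^{-m}\,r\,\mult_{y}\Gamma.\]
\begin{proof}
Let $N_{t}$ be the space of forms of degree $t$ in $V$ which vanish at $y$, and let $h(t)$ be its codimension. The function $h$ is non-decreasing, $h(1)=r$ and $h(t)\le[\kappa(y):\kappa]$. For $1\le i\le m$, let $t_{i}\ge1$ be the least $t$ such that the base locus of $N_{t}$ has codimension at least $i$ at $y$. Put $t_{0}=1$. These numbers play the role of the inverse successive minima of \cite{ai20}.

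Suppose that $t_{i}>t_{i-1}$. The base locus of $N_{t_{i}-1}$ contains a subvariety through $y$ of dimension at least $m-i+1$. A form of degree less than $t_{i}$ vanishes on this subvariety if and only if it vanishes at $y$. Apply Lemma~\ref{freiman} in its function field to the dehomogenized forms of degree $t_{i-1}$, with $a=\lfloor(t_{i}-1)/t_{i-1}\rfloor$. We get
\[h(t_{i})\ge\gamma_{m}^{-1}(t_{i}/t_{i-1})^{m-i+1}h(t_{i-1}).\]
This also holds if $t_{i}=t_{i-1}$. Taking the product over $i$,
\begin{equation}\label{residue}
[\kappa(y):\kappa]\ge\gamma_{m}^{-m}\,r\,t_{1}\cdots t_{m}.
\end{equation}

Now choose general $f_{i}\in N_{t_{i}}$. They form a system of parameters at $y$. The degree of their common zero locus outside the base loci is the intersection number of the moving parts of the $N_{t_{i}}$. It is at least $t_{1}\cdots t_{m}L'^{m}$, since $V'^{t_{i}}\subset N_{t_{i}}$. As $L$ is globally generated, the other contributions to the intersection product are non-negative \cite[\S 12.2]{ful98}. Hence
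\[t_{1}\cdots t_{m}(L^{m}-L'^{m})\ge[\kappa(y):\kappa]\mult_{y}\Gamma,\]
and we conclude by \eqref{residue}.
\end{proof}
\end{lemma}

\section{An asymptotic Lech inequality}\label{sec:lech}

Let $\kappa$ be an infinite field with $[\kappa:\kappa^{p}]=p^{\tau}<\infty$. Let $X=\spec A$ be a variety of dimension $n$ over $\kappa$, and $z\in X$ a closed point. Let $Y\to X$ be a projective birational morphism with $Y$ normal, and $\O(1)$ a very ample line bundle on $Y$. Choose a projective compactification $\bar{Y}\to\bar{X}$, with $\bar{Y}$ normal, on which $\O(1)$ extends to a relatively ample line bundle. We call a subvariety \emph{vertical} if it lies over $z$.

Fix $e\ge1$, and put $L_{0}=\O(e)$ and $M_{0}=H^{0}(Y,L_{0})$. A submodule $M\subset M_{0}$ is \emph{admissible} if $M_{0}/M$ is supported at $z$. In this case we write $\ell(M)=\dim_{\kappa}M_{0}/M$. The base ideal $\mf{b}\subset\O_{Y}$ of $M$ is trivial away from the fibre $Y_{z}$. On a blow-up of $\bar{Y}$ with centre in $Y_{z}$ which makes $\mf{b}$ invertible, put $L_{M}=\mf{b}L_{0}$.

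If $\Gamma$ is an effective $m$-cycle on $Y$ without vertical components, define
\[\delta_{\Gamma}(M)=L_{0}^{m}\cdot\Gamma-L_{M}^{m}\cdot\Gamma,\]
using closures and strict transforms. This number only depends on a neighbourhood of $Y_{z}$. In particular, we may twist by an ample line bundle on $\bar{X}$ and assume that $L_{0}$ and $L_{M}$ are globally generated.

The following lemma is a projective analogue of the asymptotic Lech inequality of \cite{hmqs20}. Its proof adapts the uniform estimates for Hilbert--Kunz functions of \cite{tuc12}.

\begin{lemma}\label{lech}
Assume that $m\ge1$ and that $\mult_{y}\Gamma\le b$ for every closed point $y\in Y\setminus Y_{z}$. For every large enough $e$, there is a constant $C$ such that
\[\delta_{\Gamma}(M)\le m!\,(b+2)\,\ell(M)+C\]
for all admissible $M$.
\begin{proof}
Embed $Y$ in $\operatorname{Proj}S$ by means of $\O(1)$, where $S$ is a polynomial ring over $A$. Take $e$ large enough that $S_{e}\to M_{0}$ is onto. Let $I\subset S$ be the saturated ideal of the base scheme of $M$. Some linear form is a non-zero-divisor on $S/I$, so $\dim_{\kappa}(S/I)_{j}\le\ell(M)$ for $j\le e$.

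Let $G$ be a finitely generated, non-negatively graded $S$-module, and $q$ a power of $p$. Write $G^{(q)}$ for the pushforward of $G$ by the $q$-th power Frobenius, graded by $G^{(q)}_{j}=\bigoplus_{0\le i<q}G_{qj+i}$. Let $u(G)$ be the dimension over $\kappa$ of the image of $G_{e}$ in the global sections of the sheaf $\widetilde{G/IG}(e)$. Suppose that $G'\to G\to T\to0$ is exact and that $T$ has $s$ homogeneous generators after localizing at $z$. Then
\begin{equation}\label{subadd}
u(G)\le u(G')+\dim_{\kappa}(T/IT)_{e}\le u(G')+s\,\ell(M).
\end{equation}

Let $F$ be the direct sum of the homogeneous coordinate rings $F_{i}$ of the components of $\Gamma$, repeated according to their coefficients. Let $\mc{F}$ be the associated sheaf, and put
\[w(q)=q^{-\tau-m-1}u(F^{(q)}).\]
Note that $u(F^{(q)})=q^{\tau}\sum_{0\le i<q}h_{q}(qe+i)$, where $h_{q}(j)$ is the dimension of the image of $F_{j}$ in the sections of $(\mc{F}/\mf{b}^{[q]}\mc{F})(j)$. Multiplying by a general linear form, we see that $h_{q}$ is non-decreasing. The same holds for each $F_{i}$. We now estimate $w$ in three ways.

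First, $\mf{b}^{[q]}\subset\mf{b}^{q}$. For large $q$, it follows that $h_{q}(qe)$ is at least the sum, over the components of $\Gamma$, of $h^{0}(qL_{0})$ on the closure minus $h^{0}(qL_{M})$ on the strict transform. By asymptotic Riemann--Roch,
\[\delta_{\Gamma}(M)\le m!\liminf_{q}w(q).\]

Second, $F_{i}^{(p)}$ has rank $p^{\tau+m+1}$ over $F_{i}$. It thus contains a sum of $p^{\tau+m+1}$ modules $F_{i}(-a)$, with $a\ge0$, such that the quotient $T_{i}$ has Krull dimension at most $m$. After localizing at $z$, the module $T_{i}^{(q)}$ has $O(q^{\tau+m})$ generators. By \eqref{subadd} and the monotonicity of $h_{q}$,
\[w(pq)\le w(q)+C_{1}\ell(M)/q,\]
where $C_{1}$ is independent of $e$, $M$ and $q$. Hence $\liminf_{q}w(q)\le w(q_{0})+2C_{1}\ell(M)/q_{0}$ for every $q_{0}$.

Third, the normalized Hilbert--Kunz functions of the localizations of an $F$-finite domain converge uniformly to the Hilbert--Kunz multiplicity \cite{pol18}, which is at most the multiplicity. So, for large $q_{0}$, the fibres of the sheaf associated with $F^{(q_{0})}$ have dimension at most $s=(b+1)q_{0}^{\tau+m+1}$ at all closed points off $Y_{z}$. This sheaf is then generated off $Y_{z}$ by $s+n$ general homogeneous elements of large degree. The quotient $T$ of $F^{(q_{0})}$ by these elements has $\dim_{\kappa}T_{e}<\infty$ for large $e$, and \eqref{subadd} gives
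\[u(F^{(q_{0})})\le(s+n)\ell(M)+\dim_{\kappa}T_{e}.\]
The lemma follows by choosing $q_{0}\ge n+2C_{1}$ large, and then $e$ large.
\end{proof}
\end{lemma}

\section{Modifications with bounded singularities}

We will recognize bounded points by means of differential forms.

\begin{lemma}\label{criterion}
Let $Y$ be a normal $k$-variety of dimension $N$ with a reduced divisor $D$. Let $y$ be a point of codimension $n\ge2$ with $\mu=\mult_{y}Y<p$. Let $\omega\neq0$ be a rational $N$-form which has no poles on the normalized blow-up of $\spec\O_{Y,y}$ at $y$. Then $y$ is $b$-bounded for
\[b=\mult_{y}(\dv\omega+D)+n\mu.\]
\begin{proof}
For an exceptional prime divisor $E$ of the blow-up, put $m_{E}=\operatorname{ord}_{E}\mf{m}_{y}$. Let $d_{E}$ be its degree over the residue field $k(y)$, with respect to the tautological line bundle. We have $\sum m_{E}d_{E}=\mu$, and $\mult_{y}\dv h=\sum d_{E}\operatorname{ord}_{E}h$ for every rational function $h\neq0$, see \cite{ree61}.

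Let $s_{1},\dots,s_{N-n}\in\O_{Y,y}$ lift a separating transcendence basis of $k(y)/k$. Let $x_{1},\dots,x_{n}$ generate a reduction of $\mf{m}_{y}$, and put $f=(s,x)$. Then $\mu_{y}(f)=\mu<p$, so $df\neq0$.

Each $E$ lies over the exceptional divisor of the blow-up of $\A^{N}$ along $x=0$, with ramification index $m_{E}$. Since $m_{E}d_{E}<p$ and $k(y)/k(s)$ is separable, this extension of discrete valuations is tame. Hence $\operatorname{ord}_{E}df=nm_{E}-1$. Taking $h=df/\omega$, we obtain
\[\mult_{y}R(f)\le\mult_{y}\dv\omega+n\mu.\]
A linear change of $x$ does not affect $R(f)$. After a general one, $\nu_{y}(f)=\mult_{y}(R(f)+D)$.
\end{proof}
\end{lemma}

Define $b_{1}=1$ and, for $n\ge2$,
\[B_{n}=(n+3)\,n!\left((2n+1)^{n+2}b_{n-1}+2\right),\qquad b_{n}=n\,\gamma_{n}^{n}B_{n}.\]
Since $\gamma_{n}\le(5n)^{n}$, we have $b_{n}\le(5n)^{n^{2}+2n+3}b_{n-1}$. It follows that, for $c\ge2$,
\begin{equation}\label{constant}
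(2c+1)^{c+2}b_{c}\le(5c)^{2c^{3}}.
\end{equation}

\begin{proposition}\label{bounded}
Let $Z$ be a normal projective $k$-variety of dimension $N\ge2$, and $D$ the support of an effective Cartier divisor. Assume that $p>b_{n}$. There is a projective birational morphism $Y\to Z$, with $Y$ normal, such that every point of $Y$ lying over a point of codimension at most $n$ is $b_{n}$-bounded for the reduced inverse image of $D$.
\begin{proof}
For $n=1$ take $Y=Z$. Let $n\ge2$, and let $Y\to Z$ be a solution for $n-1$. The image in $Z$ of the points which are not $b_{n-1}$-bounded is closed of codimension at least $n$. It therefore contains only finitely many points of codimension $n$. Let $z$ be one of them.

Lift a transcendence basis of $k(z)/k$ to $\O_{Z,z}$, and let $\kappa$ be the field it generates. Then $z$ is a closed point of an affine $\kappa$-variety $X$ of dimension $n$ obtained by localizing $Z$. Shrink $X$ so that every point of $Y_{X}$ off the fibre $Y_{z}$ is $b_{n-1}$-bounded. Fix a very ample line bundle $\O(1)$ on $Y$, and use the notation of Section~\ref{sec:lech} for $Y_{X}\to X$.

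An admissible $M$ is a fractional ideal on $X$. Let $Y_{M}$ be the normalization of its blow-up. It agrees with $Y_{X}$ away from $z$, and $L_{M}$ descends to a relatively ample line bundle on it.

It is enough to find, for every large $e$, an admissible $M$ such that all points of $Y_{M}$ over $z$ are $b_{n}$-bounded. Indeed, $Y$ is the blow-up of $Z$ in the pushforward of $\O(e)$. Replace this sheaf by a coherent subsheaf which has stalk $M_{z}$ at each of the points $z$ and is unchanged away from their closures. Its normalized blow-up is a solution for $n$.

Let $K$ be the divisor of a fixed rational $N$-form over $k$. On each model of $X$, write again $D$ for the closure of the reduced inverse image of $D\cap X$. Define
\[\Phi(M)=(K+D)\cdot L_{M}^{n-1}+(n+2)L_{M}^{n}+B_{n}\ell(M).\]
This integer may be computed on any normal blow-up of the compactification of $Y_{X}$, with centre in $Y_{z}$, which carries $L_{M}$. Differences of its values only depend on a neighbourhood of the fibre over $z$.

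\emph{The function $\Phi$ is bounded below.} Apply Proposition~\ref{projection} to $Y$ with $c=n$, and put $b'=(2n+1)^{n+2}b_{n-1}$. Both $Y$ and $R+D$ have multiplicity at most $b'$ at all points of $Y_{X}\setminus Y_{z}$.

On a normal blow-up of $Y_{X}$, the divisor $K$ is linearly equivalent to $R'-(N+1)\pi^{*}\O(1)$, where $R'$ is the effective ramification divisor over $\P^{N}$. We estimate the contributions to $\Phi(M)-\Phi(M_{0})$. The term $-(N+1)\pi^{*}\O(1)$ contributes non-negatively, since $L_{0}-L_{M}$ is effective and vertical and the line bundles involved are nef on the fibre. The vertical part of $R'+D$ has non-negative degree for $L_{M}$ and a fixed degree for $L_{0}$. Let $\Gamma$ be the non-vertical part of $R+D$. We get
\[\Phi(M)\ge B_{n}\ell(M)-\delta_{\Gamma}(M)-(n+2)\delta_{Y_{X}}(M)-C\]
for a constant $C$. By Lemma~\ref{lech} and the definition of $B_{n}$, the right hand side is bounded below when $e$ is large.

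\emph{A module $M$ minimizing $\Phi$ has the required property.} By openness, it suffices to consider a closed point $y$ of the fibre of $Y_{M}$ over $z$. Let $M'\subset M$ be the admissible submodule of sections vanishing at $y$. Put $r=\dim_{\kappa}M/M'$, $L=L_{M}$ and $L'=L_{M'}$.

Choose a normal model $Y''$ as above which dominates $Y_{M'}$ and the blow-up of $Y_{M}$ at $y$. On it, $E=L-L'$ is effective and vertical. After a twist, $M$ and $M'$ are generated by global linear systems $V\supset V'$ with $V/V'=M/M'$, to which Lemma~\ref{albanese} applies. With $\epsilon=r\gamma_{n}^{-n}$, it gives
\begin{equation}\label{drop1}
L^{n}-L'^{n}\ge\epsilon\mult_{y}Y_{M}.
\end{equation}
For a prime divisor $\Theta$ on $Y''$, write $\mult_{y}\Theta$ for the multiplicity of its pushforward to $Y_{M}$. The same lemma gives
\begin{equation}\label{divisors}
L^{n-1}\cdot\Theta\ge\epsilon\mult_{y}\Theta,\qquad(L^{n-1}-L'^{n-1})\cdot\Theta\ge\epsilon\mult_{y}\Theta\ \text{ if }\Theta\not\subset E.
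\end{equation}
When $\mult_{y}\Theta=0$, these inequalities follow from nefness.

The components of the reduced divisor $D$ which lie in $E$ have total $L'$-degree at most $E\cdot L'^{n-1}\le L^{n}-L'^{n}$. Hence \eqref{divisors} implies
\begin{equation}\label{drop2}
D\cdot L^{n-1}-D\cdot L'^{n-1}+(L^{n}-L'^{n})\ge\epsilon\mult_{y}D.
\end{equation}

To treat $K$ we combine Frobenius with Castelnuovo--Mumford regularity, as in \cite{kee08}. We work over the affine scheme $X$. Let $g:Y''\to Y_{M'}$ be the natural map, and put $\mc{G}=g_{*}\O(K)$. The line bundle $L'$ is ample and globally generated on $Y_{M'}$, whose fibres over $X$ have dimension less than $n$. By Serre vanishing, $\mathrm{Fr}^{a}_{*}\mc{G}\otimes L'^{\otimes n}$ is $0$-regular for large $a$, hence globally generated.

The Cartier operator $\mathrm{Fr}^{a}_{*}\mc{G}\to\mc{G}$ is onto at the points of codimension $1$ of $Y_{M'}$. So there is a section $\omega$ of $K+nL'$ on $Y''$, regular over $X$, which vanishes along no vertical divisor of $Y_{M'}$.

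Let $G'$ be its divisor. The vertical components of $G'$ are contracted by $g$, so they have $L'$-degree zero. As a section of $K+nL$, the form $\omega$ has divisor $G=G'+nE$, which is effective over $X$. By \eqref{divisors},
\begin{equation}\label{drop3}
(K+nL)\cdot L^{n-1}-(K+nL')\cdot L'^{n-1}=G\cdot L^{n-1}-G'\cdot L'^{n-1}\ge\epsilon\mult_{y}G.
\end{equation}

The left hand sides of \eqref{drop1}, \eqref{drop2} and \eqref{drop3} add up to $\Phi(M)-\Phi(M')+B_{n}r$, which is at most $B_{n}r$ by minimality. Therefore
\[\mult_{y}Y_{M}+\mult_{y}(G+D)\le\gamma_{n}^{n}B_{n}<p.\]
Trivialize $L$ at $y$ and apply Lemma~\ref{criterion} to $\omega$. It shows that $y$ is $b_{n}$-bounded.
\end{proof}
\end{proposition}

\section{Proof of the main theorem}

We use two known results.

The first is Temkin's stable modification theorem \cite[Theorem 1.5 and \S1]{tem10}. Let $C\to S$ be a flat separated curve of finite type over a variety, not necessarily proper, and let $D\subset C$ be a closed subscheme, flat of relative dimension $0$. Assume that the generic fibre of $C$ is smooth and that of $D$ is \'etale. After a generically \'etale alteration of $S$, the pair $(C,D)$ has a \emph{stable modification}. This is a projective modification, trivial on the generic fibre, which is a nodal curve with an \'etale marking in its smooth locus. Stability is preserved by base change and by \'etale localization on $C$. Over a normal base, every other semistable modification factors through the stable one, which is therefore unique.

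The second is Gabber's modification theorem \cite[VIII 1.1 and VI 3.2]{ilo14}. Let a finite group $G$ of order prime to $p$ act generically freely on a quasi-projective log regular $k$-scheme $W$. Then there is an equivariant projective modification $W'\to W$ such that $W'/G$ is log regular, for a boundary containing the image of the inverse image of the boundary of $W$.

We prove Theorem~\ref{main} by induction on $N=\dim Z$, keeping $c$ fixed. For $N\le1$ it is enough to normalize. Let $N\ge2$. A closed subset of dimension less than $N-c$ in a modification of $Z$ has image of codimension greater than $c$, so we may discard it. By Chow's lemma, compactification, blowing up and normalization, we may thus assume that $Z$ is normal and projective and that $D$ supports a Cartier divisor.

Take $Y\to Z$ as in Proposition~\ref{bounded} with $n=c$, and write $D$ also for the reduced inverse image. Take $\pi$ as in Proposition~\ref{projection}. Let $P\to B_{0}=\P^{N-1}$ be the $\P^{1}$-bundle obtained by blowing up $o$. As $\pi$ is \'etale over $o$, we may replace $Y$ by its pullback to $P$. By \eqref{constant}, there is an open subset $Z^{\circ}$, with complement of codimension greater than $c$, whose inverse image $Y^{\circ}$ has the following property:
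\begin{equation}\label{tame}
Y\to P\text{ and }R+D\to B_{0}\text{ have local degree less than $p$ on }Y^{\circ}.
\end{equation}
We have no control on the ramification outside $Y^{\circ}$. This is why we work with the stable modification, which is local on the curve.

By \eqref{tame}, the components of $R+D$ which meet $Y^{\circ}$ are generically \'etale over $B_{0}$. The generic fibre of $Y^{\circ}\to B_{0}$ is then smooth: it is \'etale over a line away from $R$, and regular with separable residue fields along $R$.

Flatten $Y$ and $D$ over a modification of $B_{0}$, apply Temkin's theorem to the part lying over $Y^{\circ}$, and pass to a normal projective Galois alteration. We get a normal projective modification $B\to B_{0}$, a flat model $C\to B$ of $Y^{\circ}$, and a finite normal Galois cover $B'\to B$ over which $(C,D)$ has a stable modification.

Choose a closed subset $T\subsetneq B$ such that the following hold over its complement.
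\begin{itemize}
\item The stable modification is smooth and equal to the pullback of $(Y^{\circ},D)$.
\item The reduced union of those components of $\pi(R+D)$ which are generically \'etale over $B_{0}$ pulls back to an \'etale scheme.
\end{itemize}

Apply the induction hypothesis to $(B,T)$. It discards a subset of $B$ of codimension greater than $c$. The inverse image of this subset in $C$ has codimension greater than $c$, and we remove its image from $Z^{\circ}$. We may now assume that $B$ is smooth and quasi-projective, that $T$ is a strict normal crossings divisor, and that $C\to Z^{\circ}$ is projective and birational.

Put $a=(p-1)!$. After adjoining roots of unity, Kawamata's construction \cite[Theorem 17]{kaw81}, \cite[3.19]{ev92} gives a finite Galois cover $B_{1}\to B$, with group $G_{1}$ of order prime to $p$, with the following properties. The variety $B_{1}$ is smooth, the inverse image of $T$ has strict normal crossings, and the pullback of each component of $T$ is divisible by $a^{2}$.

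\begin{lemma}\label{local}
\'Etale locally on $C_{B_{1}}$, the pair $(C,D)_{B_{1}}$ has a semistable modification.
\begin{proof}
We may work with strict henselizations at a point of $C_{B_{1}}$ and at its images. Let $y$ be its image in $Y^{\circ}$. By \eqref{tame}, $Y^{\sh}\to P^{\sh}$ is finite of degree less than $p$. By purity it is \'etale away from the image $\Delta$ of the germ of $R+D$ at $y$. Moreover, $\Delta$ is finite of degree less than $p$ over $B_{0}^{\sh}$.

Let $t_{i}$ be local equations for the components of $T$. Let $S_{1}$ and $S_{2}$ be the covers of $B^{\sh}$ obtained by extracting their $a$-th and $a^{2}$-th roots. Then $B_{1}^{\sh}$ maps to $S_{2}$.

By Abhyankar's lemma, $\Delta$ splits over $S_{1}\setminus T$ into disjoint sections $\sigma_{j}$, and these extend to $S_{1}$. In a fibre coordinate, each difference $\sigma_{j}-\sigma_{l}$ is a unit times a monomial. Among the three differences of any three sections, one must then divide the others. So the cross-ratios extend to morphisms $S_{1}\to\P^{1}$. Add three disjoint sections away from the centre. We obtain a stable pointed curve of genus $0$ over $S_{1}$ which is a modification of $P_{S_{1}}$, trivial away from $T$. Let $Q$ be its restriction over the strict henselization of $P_{S_{1}}$.

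The scheme $Q$ is log regular for the boundary formed by $T$ and the $\sigma_{j}$. Away from the boundary, $Y^{\sh}$ defines a finite \'etale cover of $Q$ whose monodromy group has order dividing $a$. By logarithmic purity \cite[Theorem 7.6]{ill02}, the normalization of $Q$ in this cover is Kummer \'etale.

Pull it back to $S_{2}$ and normalize. \'Etale locally, a component of the resulting cover is trivial at an unmarked smooth point. At a marked point it extracts an $m$-th root of the equation of the marking, for some $m$ dividing $a$. At a node $uv=h^{a}$ it is given by $u=u'^{m}$, $v=v'^{m}$ and $u'v'=h^{a/m}$.

The cover is thus a nodal curve, and the reduced inverse image of the sections is \'etale and lies in its smooth locus. The strict transform of $D$ is a union of components of this inverse image. Base change to $B_{1}^{\sh}$ gives the required modification.
\end{proof}
\end{lemma}

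We now glue. Let $B''$ be the normalization of $B$ in a compositum of the function fields of $B'$ and $B_{1}$. Let $C''\to C_{B''}$ be the stable modification. By uniqueness, the Galois group of $B''/B$ acts on it. Let $W$ be the quotient of $C''$ by the Galois group of $B''/B_{1}$. It is normal and projective over $C_{B_{1}}$, and it carries a generically free action of $G_{1}$. The morphism $W/G_{1}\to Z^{\circ}$ is projective and birational.

We claim that $W$, with the strict transform of $D$, is semistable over $B_{1}$. This is \'etale local on $C_{B_{1}}$, so we may take a semistable modification $C'$ as in Lemma~\ref{local}. By minimality there is an equivariant morphism $C'_{B''}\to C''$, and it descends to a proper birational morphism $\phi:C'\to W$.

A modification between semistable curves only contracts trees of smooth rational curves. The geometric fibres of $\phi$ are therefore subschemes of nodal curves supported on points or on such trees, and they have $H^{1}(\O)=0$. By \cite[Corollary 1.5]{knu83}, the sheaf $\phi_{*}\O_{C'}=\O_{W}$ is flat over $B_{1}$ and its formation commutes with base change. Hence $W_{B''}=C''$. The marking of $C'$ pulls back to that of $C''$, and the claim follows.

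The curve $W$ is smooth away from $T$. It is thus log regular for the boundary formed by the marking and the inverse image of $T$, and this boundary contains the inverse image of $D$. By Gabber's theorem, $W/G_{1}$ has a log regular projective modification whose boundary contains the inverse image of $D$.

Toric resolution \cite{niz06} gives a further projective modification $Z'$ which is regular, hence smooth, and whose boundary has strict normal crossings. The inverse image of $D$ in $Z'$ is a divisor contained in this boundary, so it has strict normal crossings too. Theorem~\ref{main} is proved.

\subsection*{Corollaries}
Let $X$ be as in Corollary~\ref{essential}. Spreading out, $X$ is obtained from a $k$-variety $Z$ by localizing the base, and $D$ extends to a closed subset of $Z$. The local rings of $X$ are local rings of $Z$ of dimension at most $c$. So $X$ lies in the open subset $Z^{\circ}$ of Theorem~\ref{main}, and we take $X'=Z'\times_{Z^{\circ}}X$. Corollary~\ref{fields} is the special case in which the base is a field.

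\begin{thebibliography}{BGMW11}

\bibitem[Abh66]{abh66} S. S. Abhyankar, \emph{Resolution of singularities of embedded algebraic surfaces}, Academic Press, 1966.

\bibitem[AdJ97]{adj97} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6 (1997).

\bibitem[AI20]{ai20} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[BGMW11]{bgmw11} E. Bierstone, D. Grigoriev, P. Milman and J. W{\l}odarczyk, \emph{Effective Hironaka resolution and its complexity (with appendix on applications in positive characteristic)}, arXiv:1206.3090.

\bibitem[BP96]{bp96} F. Bogomolov and T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. 3 (1996).

\bibitem[CP19]{cp19} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[Cut09]{cut09} S. D. Cutkosky, \emph{Resolution of singularities for 3-folds in positive characteristic}, Amer. J. Math. 131 (2009).

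\bibitem[EV92]{ev92} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[Ful98]{ful98} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HMQS20]{hmqs20} C. Huneke, L. Ma, P. H. Quy and I. Smirnov, \emph{Asymptotic Lech's inequality}, Adv. Math. 372 (2020).

\bibitem[Ill02]{ill02} L. Illusie, \emph{An overview of the work of K. Fujiwara, K. Kato, and C. Nakayama on logarithmic \'etale cohomology}, Ast\'erisque 279 (2002).

\bibitem[ILO14]{ilo14} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem[Kaw81]{kaw81} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[Kee08]{kee08} D. Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008).

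\bibitem[Knu83]{knu83} F. Knudsen, \emph{The projectivity of the moduli space of stable curves, II}, Math. Scand. 52 (1983).

\bibitem[MR10]{mr10} M. Matolcsi and I. Z. Ruzsa, \emph{Sumsets and the convex hull}, in Additive number theory, Springer, 2010.

\bibitem[Niz06]{niz06} W. Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[Pol18]{pol18} T. Polstra, \emph{Uniform bounds in F-finite rings and lower semi-continuity of the F-signature}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[PS26]{ps26} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Ree61]{ree61} D. Rees, \emph{Degree functions in local rings}, Proc. Cambridge Philos. Soc. 57 (1961).

\bibitem[Tem10]{tem10} M. Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010).

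\bibitem[Tuc12]{tuc12} K. Tucker, \emph{F-signature exists}, Invent. Math. 190 (2012).

\end{thebibliography}

\end{document}
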